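# Bulk and edge asymptotics of eigenvalue correlations for deformed bi-invariant ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The eigenvalue statistics of a bi-unitarily invariant random matrix can be expressed exactly through its singular values. Adding a deterministic matrix of full rank destroys this invariance. For the sum, the limiting eigenvalue density and a local law are known, but the correlations on the scale of the eigenvalue spacing have remained open beyond Gaussian noise. We determine them for $A+UT$, where $A$ and $T$ are bounded deterministic matrices, possibly non-normal, and $U$ is Haar unitary or Haar orthogonal. In the unitary case we obtain the complex Ginibre process in the bulk and at regular edges. In the orthogonal case we obtain the real Ginibre process around the real axis, in the bulk and at regular edges, and the complex Ginibre process at non-real bulk points. This gives bulk universality in the deformed single ring theorem. It also proves, for these ensembles and with an explicit constant, Tarnowski's square root law for the real eigenvalues in the bulk.

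## 1 Introduction

The singular values of a matrix constrain its eigenvalues without determining them. Once the singular vectors are Haar distributed, they do determine the law of the eigenvalues. On the global scale this is the single ring theorem [1], refined to a local law in [2]. For unitary singular vectors and finite matrix size $n$, the relation was made explicit by Kieburg and Kösters [3] and by Allard and Kieburg [4].

For instance, suppose that the squared singular values form a polynomial ensemble with kernel $K_n$, polynomial in its second argument. By [4, Theorem 1.4], a squared eigenvalue modulus has the density
$$\rho_{\rm EV}(r)=\partial_r\int_0^\infty\frac{dt}{(1+t)^{n+1}}\int_0^r dx\,\Big(1-\frac xr\Big)^{n-1}K_n(x,-rt).\tag{1.1}$$
The singular values are probed at a negative argument and integrated against weights that do not depend on the ensemble. Allard [5] derived local limits at the origin from such formulas, by rescaling the integration variables and controlling the non-compact part of the integral.

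We study local limits for the *deformed* ensemble
$$X=A+UT,\qquad A,T\in\mathbb F^{n\times n}\ \text{deterministic}.\tag{1.2}$$
Either $\beta=2$, $\mathbb F=\mathbb C$ and $U$ is Haar on $\mathrm U(n)$, or $\beta=1$, $\mathbb F=\mathbb R$ and $U$ is Haar on $\mathrm O(n)$. This includes $A+U$ and, after conditioning, the sum of $A$ and any bi-invariant matrix.

The Brown measure of such sums was computed by Biane and Lehner [6] and by Bercovici and Zhong [7]. Ho and Zhong [8] proved the deformed single ring theorem and a local law in the bulk. Outliers and spectral boundaries are studied in [9, 10]. These results stop above the spacing scale $n^{-1/2}$. To our knowledge, universality on that scale for full-rank deformations has so far required noise with independent entries. The closest works are those of Maltsev and Osman [11], Osman [12] and Dubova and Yang [13] on $A$ plus a Ginibre matrix, and [14] at the edge. Even for $A+U$, the local statistics were unknown.

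For real matrices there is a further question. Tarnowski [15] argued heuristically that the density of real eigenvalues is proportional to the square root of the density of complex ones. He tested this on several models, including a deformed one, and left the proof as an open problem.

The goal of this article is to answer both questions for (1.2). The spectrum has no rotational symmetry, so (1.1) is not available. However, for invertible $T$, a point $z$ is an eigenvalue of $X$ exactly when $1$ is an eigenvalue of $U^*(z-A)T^{-1}$. The latter matrix has the eigenvalue law of a bi-invariant matrix, whose squared singular values $a_j(z)$ now move with $z$. Accordingly (see [16] and Lemma 4.2),
$$\mathbb E|\det(z-X)|^2=(n+1)|\det T|^2\int_0^\infty\frac{dt}{(1+t)^{n+2}}\prod_{j=1}^n\big(t+a_j(z)\big).\tag{1.3}$$
We derive exact formulas of this type for $k$ eigenvalues and then take their scaling limit.

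Several tools are borrowed. We use the partial Schur decomposition [17] together with averages of characteristic polynomials, as in [16, 11, 12]. These averages are computed by the colour–flavour transformations of [18, 19]. The use of spin variables to remove absolute values in the real case is due to Tribe and Zaboronski [20], and appears also in [12].

The main results are stated in Sections 2 and 3. Section 4 contains the formulas at finite $n$, and Sections 5 and 6 their asymptotic analysis. Section 7 lists the cases left open. The assumptions are verified for specific ensembles in Appendix A.

## 2 Scaling limits in the bulk and at the edges

We write $\langle B\rangle=n^{-1}\operatorname{Tr}B$ and $|B|^2=B^*B$. The operator norm is $\|\cdot\|$ and the Hilbert–Schmidt norm is $\|\cdot\|_2$.

### 2.1 Deterministic $A$ and $T$

We first identify the scaling. Put
$$H(z,\tau)=(1-\tau)|z-A|^2+\tau|T|^2,\qquad \phi(z,\tau)=\tfrac1n\log\det H(z,\tau).\tag{2.1}$$
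With $\tau=t/(1+t)$, the right side of (1.3) becomes $(n+1)\int_0^1e^{n\phi}d\tau$. The function $\phi$ is concave in $\tau$. One therefore expects the bulk to be the region where its maximum is interior, with eigenvalue density $\frac n\pi\partial_z\partial_{\bar z}\max_\tau\phi$. This density equals $n\kappa/\pi$, where
$$v=-\partial_\tau^2\phi,\qquad\sigma=\partial_z\partial_{\bar z}\phi,\qquad\gamma=\partial_z\partial_\tau\phi,\qquad\kappa=\sigma+|\gamma|^2/v.\tag{2.2}$$
From now on these quantities are evaluated at a point $(z_0,\tau_0)\in\mathbb C\times\mathbb R$, which may depend on $n$.

**Assumptions 2.1.** *There is $c_0>0$, independent of $n$, such that:*

1. *$\|A\|,\|T\|,|z_0|\le1/c_0$ and $H(z_0,\tau_0)\ge c_0$.*
2. *$\partial_\tau\phi(z_0,\tau_0)=0$ and $v\ge c_0$.*
3. *One of the following holds.*
   - *Bulk: $c_0\le\tau_0\le1-c_0$. We set $\omega=1$.*
   - *Outer edge: $\sqrt n\,\tau_0\to0$ and $|\gamma|\ge c_0$. We set $\omega=-\bar\gamma/|\gamma|$.*
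   - *Inner edge: $\sqrt n(1-\tau_0)\to0$ and $|\gamma|\ge c_0$. We set $\omega=\bar\gamma/|\gamma|$.*

**Remark 2.2.** The outer edge is the curve $\langle|T(z-A)^{-1}|^2\rangle=1$, and the inner edge is the curve $\langle|(z-A)T^{-1}|^2\rangle=1$. The condition on $\gamma$ says that the curve is regular at $z_0$, and $\omega$ is its normal pointing away from the bulk. In all three cases $\kappa$ stays bounded and bounded away from zero (Section 4.1). No convergence of $A$ or $T$ is required.

Let $\lambda_j$ be the eigenvalues of $X$, and let
$$\xi_n=\sum_{j=1}^n\delta_{\sqrt{n\kappa}\,\bar\omega(\lambda_j-z_0)}.\tag{2.3}$$
We write $\xi_n\Rightarrow\xi$ if $\xi_n$ converges in law for the vague topology and every moment of $\xi_n(B)$ stays bounded for compact $B$. This implies vague convergence of all correlation measures.

The limits are those of the Ginibre matrix over $\mathbb F$ with entries of variance $1/n$. We use the following known facts; see [21], with [22] for odd $n$ and [20] for the parity formula.

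- **(G1)** The Ginibre process $\sum_j\delta_{\sqrt n(\lambda_j-z_0)}$ converges in the above sense at $z_0=1/2$ and at $z_0=1$. We call the limits $\mathrm{Gin}_\beta^{\rm bulk}$ and $\mathrm{Gin}_\beta^{\rm edge}$. They are determinantal for $\beta=2$ and Pfaffian for $\beta=1$. They are simple, and their counts have exponential moments. For $\beta=1$ and $z_0=i/2$, the limit is $\mathrm{Gin}_2^{\rm bulk}$.
- **(G2)** In $\mathrm{Gin}_1^{\rm bulk}$, the number $N$ of real points in an interval of length $R$ has mean $R/\sqrt{2\pi}$ and variance $O(R)$, and $\mathbb E(-1)^N=\operatorname{erfc}(R/\sqrt2)$. Seen from a real point tending to $-\infty$, $\mathrm{Gin}_1^{\rm edge}$ converges to $\mathrm{Gin}_1^{\rm bulk}$.

The kernel of $\mathrm{Gin}_2^{\rm bulk}$ is $\pi^{-1}e^{\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2}$. At the edge it is multiplied by $\frac12\operatorname{erfc}\big((\zeta+\bar\zeta')/\sqrt2\big)$.

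**Theorem 2.3.** *Let $\beta=2$, or let $\beta=1$ and $z_0\in\mathbb R$. Under Assumptions 2.1, $\xi_n\Rightarrow\mathrm{Gin}_\beta^{\rm bulk}$ in the bulk, and $\xi_n\Rightarrow\mathrm{Gin}_\beta^{\rm edge}$ at the outer and inner edges.*

**Example 2.4.** Let $X=A+U$, with $A$ and $z_0$ bounded. The bulk assumptions hold as soon as, for some fixed $c\in(0,1)$,
$$\langle|z_0-A|^2\rangle\ge1+c,\qquad\big\langle(|z_0-A|^2+c)^{-1}\big\rangle\ge1+c.$$
Indeed, $H\ge\tau$. For $0<\tau\le c$ we have $(1-\tau)\partial_\tau\phi=\langle H^{-1}\rangle-1\ge c$, while $\partial_\tau\phi\le-c$ at $\tau=1$. The first inequality also gives $\langle(1-|z_0-A|^2)^2\rangle\ge c^2$, which bounds $v$ from below.

### 2.2 Deformed single ring ensembles

Let $X=A+U_1\Sigma U_2$, where $U_1,U_2$ are independent Haar matrices and $A$ and $\Sigma\ge0$ are deterministic and bounded. Assume that $A\to a$ and $\Sigma^2\to s$ in $*$-moments. Realise $a$ and $s$ as free elements with respect to a faithful trace $\varphi$, and put $m_z=|z-a|^2$. Consider the points $z$ with
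$$\varphi(m_z^{-1})\varphi(s)>1,\qquad\varphi(m_z)\varphi(s^{-1})>1,\qquad\varphi(\mathbf 1_{m_z=0})+\varphi(\mathbf 1_{s=0})<1.\tag{2.4}$$
The inverse moments may be infinite. The first two inequalities describe the bulk of the Brown measure [7], and the third removes finitely many points from it. Let $\kappa_\infty(z)$ be given by (2.2) for $\phi_\infty=\varphi(\log((1-\tau)m_z+\tau s))$, at its critical point in $\tau$.

**Corollary 2.5.** *Let $z$ satisfy (2.4). Then $\kappa_\infty(z)$ is well defined and positive, and $\sum_j\delta_{\sqrt{n\kappa_\infty(z)}(\lambda_j-z)}$ converges in law to:*

- *$\mathrm{Gin}_2^{\rm bulk}$, if $\beta=2$;*
- *$\mathrm{Gin}_1^{\rm bulk}$, if $\beta=1$ and $z\in\mathbb R$;*
- *$\mathrm{Gin}_2^{\rm bulk}$, if $\beta=1$, $z\notin\mathbb R$ and $s\ne(z-a^*)(z-a)$.*

The last condition is automatic unless $s$ is a scalar. No lower bound on the singular values of $\Sigma$ or $z-A$ is needed. The corollary is deduced from Theorems 2.3 and 3.1 in Appendix A.

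## 3 Non-real points and the square root law for real ensembles

**Theorem 3.1.** *Let $\beta=1$ and let Assumptions 2.1 hold in the bulk case. Suppose that*
$$\operatorname{Im}z_0\ge c_0,\qquad\big\langle|T^{\mathsf T}T-(z_0-A)^{\mathsf T}(z_0-A)|^2\big\rangle\ge c_0.\tag{3.1}$$
*Then $\xi_n\Rightarrow\mathrm{Gin}_2^{\rm bulk}$.*

**Remark 3.2.** The second condition in (3.1) cannot be dropped. Take $n$ even, $T=1$, $z_0=i$, and $A$ antisymmetric with $A^2=-2$. Assumptions 2.1 hold with $\tau_0=1/2$. The matrix $U^{\mathsf T}(i-A)$ is complex orthogonal with determinant $\det U$, so it has the eigenvalue $1$ whenever $\det U=-1$. Hence $i$ is an eigenvalue of $X$ with probability at least $1/2$.

Near a real bulk point, the second condition follows from $v\ge c_0$, with a smaller constant. Thus $n\rho$, with $\rho=\kappa/\pi$, is the density of complex eigenvalues next to the real axis. The following is then Tarnowski's law.

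**Corollary 3.3.** *Let $\beta=1$. Let $I\subset\mathbb R$ be a compact interval on which the bulk assumptions hold with a common $c_0$. The number $\mathcal N(I)$ of real eigenvalues in $I$ satisfies*
$$\frac{\mathcal N(I)}{\sqrt n}-\int_I\sqrt{\frac{\rho(x)}2}\,dx\longrightarrow0\qquad\text{in }L^2.$$

*Proof.* Fix $R\geq1$ and cut $I$ into consecutive intervals $[x_i,x_i+R/\sqrt{n\kappa(x_i)})$, with one shorter remainder. Since $\kappa$ is uniformly Lipschitz, their number is $(1+o(1))R^{-1}\sqrt n\int_I\sqrt\kappa$.

If conjugation-symmetric configurations converge to a simple one, each real limit point is eventually approximated by a real point. So Theorem 2.3 applies to the real counts. It applies uniformly in $x_i$, because $z_0$ may depend on $n$. By (G2), for large $n$ each count is within $C\sqrt R$ of $R/\sqrt{2\pi}$ in $L^2$. The triangle inequality gives a total error $C\sqrt{n/R}+o(\sqrt n)$, and we let $R\to\infty$. ∎

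## 4 Proof: Exact formulas at finite $n$

Fix $k\ge1$, even if $\beta=1$, and let $n$ be large. Constants $c,C>0$ do not depend on $n$. The symbols $c_n,c_n',c_n'',C_n$ denote non-zero constants that depend only on $n$, $k$ and $\beta$.

### 4.1 Smoothing and notation

The matrices $UT$ and $U|T|$ have the same law. We replace $|T|^2$ by a random matrix $S$ over $\mathbb F$, independent of $U$. Its density is smooth and has compact support among the positive definite matrices within distance $\varepsilon_n\le n^{-3}$ of $|T|^2$.

If $\varepsilon_n$ is small enough, no eigenvalue moves by more than $1/n$, whatever $U$ is. So it suffices to prove the theorems for $T=S^{1/2}$. Then $X$ has a density, and its spectrum is almost surely simple. We keep the original $z_0,\tau_0$ and the numbers (2.2). The smoothing changes $\phi$ and its derivatives by $O(n^{-3})$, which affects no estimate below. All estimates are uniform in $S$.

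With blocks of size $n$, define
$$F(z)=\begin{pmatrix}z-A\\T\end{pmatrix},\quad\dot F=\begin{pmatrix}1\\0\end{pmatrix},\quad g=\begin{pmatrix}1-\tau_0&0\\0&\tau_0\end{pmatrix},\quad q=\begin{pmatrix}-1&0\\0&1\end{pmatrix}.$$
Put $F=F(z_0)$, $H=F^*gF$, $\Delta=F^*qF$ and $\dot F_\perp=\dot F-FH^{-1}F^*g\dot F$. Differentiating (2.1) gives
$$\langle H^{-1}\Delta\rangle=0,\quad v=\langle(H^{-1}\Delta)^2\rangle,\quad\sigma=\langle H^{-1}\dot F_\perp^*g\dot F_\perp\rangle,\quad\gamma=\langle H^{-1}F^*q\dot F_\perp\rangle.\tag{4.1}$$
The first identity implies $\langle H^{-1}S\rangle=1$. Moreover, at any point $(z,\tau)$ where $H$ is invertible,
$$\langle\dot F_\perp^*g\dot F_\perp\rangle=\tau(1-\tau)\langle H^{-1}S\rangle.\tag{4.2}$$
Hence $\sigma\ge c$ in the bulk. For $\tau\in\{0,1\}$, the non-negative matrix in (4.2) vanishes, so $\sigma\to0$ at the edges. In all cases $c\le\kappa\le C$.

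For $k\times k$ matrices $Z$ and $\Theta$, put
$$\mathbf F(Z)=1\otimes F(0)+Z\otimes\dot F,\qquad\mathbf g(\Theta)=1\otimes g+(\Theta-\tau_0)\otimes q,$$
$$\mathcal H(Z,\Theta)=\mathbf F(Z)^*\mathbf g(\Theta)\mathbf F(Z).$$
Thus $\mathbf g(\Theta)$ acts as $1-\Theta$ on the upper blocks and as $\Theta$ on the lower ones. We use $g$ and $\mathbf g$ for other block sizes too.

### 4.2 Counting invariant subspaces

The invariant subspaces $\mathcal V\subset\mathbb F^n$ of dimension $k$ correspond to the sets $\{z_1,\dots,z_k\}$ of eigenvalues, closed under conjugation if $\beta=1$. Define
$$\chi(z)=\frac{\det(z-X)}{\prod_i(z-z_i)},\qquad\mathcal J=\prod_i\chi(z_i)\ \ (\beta=1),\qquad\mathcal J=\prod_i|\chi(z_i)|^2\ \ (\beta=2).$$
For $V\in\mathbb F^{n\times k}$ and $Z\in\mathbb F^{k\times k}$, put
$$W=V^*SV,\qquad Q=W-|VZ^{\mathsf T}-AV|^2,\qquad d\mu_Z=e^{-\beta n\operatorname{Tr}W/2}\,\delta(Q)\,dV\,\mathbb P(dS).$$
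The delta function refers to the density of the linear image $V^*SV$ of $S$.

That density is bounded by an $n$-dependent constant times a fixed negative power of $\det V^*V$. If $\delta(Q)$ is replaced by $\delta(Q-Q_0)$, the integral of a polynomial in $V$ is therefore continuous in $Q_0$. So such integrals can be computed by Fourier inversion at fixed $S$, whenever the Fourier transform has an integrable bound uniform in $S$.

**Proposition 4.1.** *For every bounded measurable symmetric function $f$,*
$$\mathbb E\sum_{\mathcal V}f(z_1,\dots,z_k)=c_n\int dZ\,f(\operatorname{spec}Z)\int d\mu_Z\ \mathbb E'|\mathcal J|.\tag{4.3}$$
*Here $\mathbb E'$ averages over $U$ conditioned on $UTV=VZ^{\mathsf T}-AV$. The same formula holds with $f\operatorname{sgn}\mathcal J$ on the left and $\mathbb E'\mathcal J$ on the right.*

*Proof.* Almost surely, every $\mathcal V$ is the range of a unique $V=\binom1B$. The equation $XV=VZ^{\mathsf T}$ reads
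$$Z^{\mathsf T}=X_{11}+X_{12}B,\qquad X_{21}=B(X_{11}+X_{12}B)-X_{22}B.$$
The derivative of the last expression in $B$ is $B'\mapsto B'Z^{\mathsf T}-(X_{22}-BX_{12})B'$. Since $X_{22}-BX_{12}$ has characteristic polynomial $\chi$, its real Jacobian is $|\mathcal J|$. For bounded $G=G(X,\mathcal V)$, the area formula gives
$$\mathbb E\sum_{\mathcal V}G=\int dB\,dZ\ \mathbb E\big[\delta(XV-VZ^{\mathsf T})|\mathcal J|\,G\big].$$

Let $p=\beta(n-k+1)/2-1$ and $w(V)=(\det W)^pe^{-\beta n\operatorname{Tr}W/2}$. The Haar integral of $w(Vh)$ over $h\in\mathrm{GL}_k(\mathbb F)$ depends only on $n,k,\beta$. Insert it, and change variables to $Vh$ and $h^{-1}Z^{\mathsf T}h$. The Jacobian $|\det h|^{\beta n}$ cancels against the scaling of the delta function. Up to a constant, this replaces $dB$ by $w(V)\,dV$.

Given $S$, the matrix $UTV$ is uniform among the matrices with Gram matrix $W$. In polar coordinates, Lebesgue measure on $\mathbb F^{n\times k}$ has radial part $(\det W)^p\,dW$. Averaging $\delta(XV-VZ^{\mathsf T})$ over $U$ thus gives a constant times $(\det W)^{-p}\delta(Q)$, and leaves the conditional average $\mathbb E'$. ∎

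### 4.3 Products of determinants

We use the following conventions.

- For $\beta=1$: $\operatorname{Det}$ is the Pfaffian and $\sharp$ is the transpose. The matrix $J$ is a uniformly distributed antisymmetric unitary $k\times k$ matrix. The space $\mathcal S_J$ consists of the Hermitian $\Theta$ with $J\Theta$ antisymmetric.
- For $\beta=2$: $\operatorname{Det}$ is the determinant and $\sharp$ is the adjoint. The matrix $J$ is Haar on $\mathrm U(k)$, and $\mathcal S_J$ consists of all Hermitian matrices.

The self-adjoint $k\times k$ matrices over $\mathbb F$ have real dimension $d=k+\beta k(k-1)/2$. The space $\mathcal S_J$ has real dimension $d'=\beta k^2-d$.

**Lemma 4.2.** *Let $U'$ be Haar of size $n'$, and let $M_i,T_i$ be complex $n'\times n'$ matrices, $1\le i\le k$. Put $\chi_i=\det(M_i-U'T_i)$ and $\mathbf F'=\bigoplus_i\binom{M_i}{T_i}$. Up to a constant depending only on $n',k,\beta$, the average of $\prod_i\chi_i$ $(\beta=1)$ or of $\prod_i|\chi_i|^2$ $(\beta=2)$ equals*
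$$\int dJ\int_{\Theta\in\mathcal S_J,\ 0\le\Theta\le1}d\Theta\ \frac{\operatorname{Det}[\mathbf F'^\sharp(J\otimes1)\mathbf g(\Theta)\mathbf F']}{\operatorname{Det}[J\otimes1_{n'}]}.\tag{4.4}$$

*Proof.* For Grassmann vectors, the orthogonal [19, Eq. (1)] and unitary [18] colour–flavour transformations state that
$$\mathbb E\,e^{\sum\bar\psi_iU'\psi_i}\propto\int_{\Omega=-\Omega^{\mathsf T}}\frac{e^{\frac12\sum(\Omega_{ij}\bar\psi_i\cdot\bar\psi_j+(\Omega^*)_{ij}\psi_i\cdot\psi_j)}}{\det(1+\Omega\Omega^*)^{n'/2+k-1}}\,d\Omega,$$
$$\mathbb E\,e^{\sum(\bar\psi_iU'\psi_i+\bar\eta_iU'^*\eta_i)}\propto\int_{\mathbb C^{k\times k}}\frac{e^{\sum(\Omega_{ij}\bar\psi_i\cdot\eta_j-(\Omega^*)_{ij}\bar\eta_i\cdot\psi_j)}}{\det(1+\Omega\Omega^*)^{n'+2k}}\,d\Omega.$$
Write each determinant as a Grassmann integral and apply these identities with $-T_i\psi_i$ and $-\bar\eta_iT_i^*$ in place of $\psi_i$ and $\bar\eta_i$. Integrate out the Grassmann vectors and take a Schur complement. The average is then proportional to the integral of
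$$\frac{\operatorname{Det}[P_{ij}M_i^\sharp M_j+P'_{ij}T_i^\sharp T_j]}{\operatorname{Det}[(P+P')\otimes1_{n'}]},\qquad P=\Omega^{-1},\quad P'=\Omega^*,\tag{4.5}$$
against $\det(1+\Omega\Omega^*)^{1-k}d\Omega$ for $\beta=1$, and against $\det(1+\Omega\Omega^*)^{-2k}d\Omega$ for $\beta=2$.

Take the singular value decomposition $P'=u'su$, so that $P=u's^{-1}u$. Here $u$ is Haar on $\mathrm U(k)$. For $\beta=2$, $u'$ is an independent copy of $u$. For $\beta=1$, $u'=u^{\mathsf T}J_0$, where $J_0$ is the standard symplectic matrix, and the entries of $s$ come in equal pairs. The distinct entries of $\tau=s^2/(1+s^2)$ have a density proportional to $\prod_{a<b}|\tau_a-\tau_b|^{4/\beta}$ on the unit cube.

At fixed $s$, and fixed $u'$ if $\beta=2$, the expression (4.5) is holomorphic in $u\in\mathrm{GL}_k(\mathbb C)$. Its Haar integral is therefore unchanged by $u\mapsto ru$ for every invertible $r$. The choice $r=(s+s^{-1})^{-\beta/2}$ turns $(P,P')$ into $(J(1-\Theta),J\Theta)$, with $J=u'u$ and $\Theta=u^*\tau u$. By Weyl's integration formula, given $J$, the matrix $\Theta$ is uniform on the domain in (4.4). ∎

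## 5 Proof: Bulk and edge limits

In this section the hypotheses are those of Theorem 2.3. Both factors in (4.3) are governed by the function
$$\Phi(Z,\tilde Z,\Theta)=\tfrac1n\log\det\big[\mathbf F(\tilde Z^*)^*\mathbf g(\Theta)\mathbf F(Z)\big].$$
It is holomorphic and bounded in an $n$-independent neighbourhood of $(z_0,\bar z_0,\tau_0)$.

Expanding the logarithm shows that its Taylor polynomial of order two is a combination of traces of words of length at most two in the increments. The coefficients do not depend on $k$, so they can be read off at $k=1$. This gives
$$\Phi(z_0+y,\bar z_0+\tilde y,\tau_0+\theta)=\operatorname{Tr}\Big[h(y)+\bar h(\tilde y)+\kappa y\tilde y-\frac v2\Big(\theta-\frac{\gamma y+\bar\gamma\tilde y}v\Big)^2\Big]+O_3.\tag{5.1}$$
Here $O_3$ is a uniform cubic error,
$$h(y)=\tfrac12\phi+y\,\partial_z\phi+\tfrac12y^2(\partial_z^2\phi+\gamma^2/v),$$
and $\bar h$ has the conjugate coefficients.

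We write $Z=z_0+\omega Y/\sqrt{n\kappa}$. The eigenvalues $\zeta_i$ of $Y$ are confined to a fixed disc, but $\|Y\|$ is arbitrary. With $z_i$ the eigenvalues of $Z$, put
$$D=\operatorname{diag}(z_i),\qquad\zeta=\operatorname{diag}(\zeta_i),\qquad\mathcal E=\exp\Big(\beta n\operatorname{Re}\sum_ih(z_i-z_0)\Big).$$
By (5.1), $\det\mathcal H(D,\tau_0)^{\beta/2}$ lies between $c\mathcal E$ and $C\mathcal E$.

### 5.1 The integral over frames

**Lemma 5.1.** *Let $|\mu_Z|$ be the total mass of $\mu_Z$. There are $c_n'>0$ and $\delta>0$ with the following properties.*

(a) *For fixed $Y$, $c_n'\mathcal E|\mu_Z|=v^{-d/2}e^{-\beta\|Y\|_2^2/2}+o(1)$.*

(b) *For fixed $Y$ and bounded $B$, $V^*BV-\langle H^{-1}B\rangle1_k\to0$ in probability under $\mu_Z/|\mu_Z|$.*

(c) *If $\|Z-z_0\|\le\delta$, then $c_n'\mathcal E|\mu_Z|\le Ce^{-c\|Y\|^2}$. Otherwise $c_n'\mathcal E|\mu_Z|\le e^{-cn}(1+\|Z\|)^{-cn}$.*

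*Proof.* **Gaussian representation.** Let $\Theta$ be bounded and self-adjoint over $\mathbb F$, with $\mathcal H=\mathcal H(Z,\Theta)>0$. On $\{Q=0\}$, $\operatorname{Tr}W$ equals the quadratic form of $\mathcal H$ evaluated at $V$. Hence, up to a constant depending only on $n,k,\beta$, the mass $|\mu_Z|$ is the average over $S$ of
$$(\det\mathcal H)^{-\beta/2}\,\mathsf p(0).\tag{5.2}$$
Here $\mathsf p$ is the density of $\sqrt nQ$ when $V$ is centred Gaussian with covariance $(n\mathcal H)^{-1}$. Its Fourier transform is
$$\hat{\mathsf p}(t)=\det\Big(1-\frac{2i}{\beta\sqrt n}\mathcal H^{-1}\mathcal D_t\Big)^{-\beta/2},\qquad\mathcal D_t=\mathbf F(Z)^*(t\otimes q)\mathbf F(Z).$$

To bound it, conjugate $Z$ and $t$ by a complex unitary so that $Z=D+N$, with $N$ strictly upper triangular. Put $\varrho=1+\|Z\|$. The $(i,j)$ block of $\mathcal D_t$ is
$$t_{ij}F(z_i)^*qF(z_j)+O\Big(\varrho^2\max_{a+b<i+j}|t_{ab}|\Big).$$
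The matrix $F(z_i)^*qF(z_j)=\Delta+o(1)$ is bounded. Since $v\ge c_0$, at least $cn$ of its singular values exceed $c$.

Choose $(i,j)$ maximising $|t_{ij}|(C'\varrho^2)^{-i-j}$, with $C'$ large. The error term is then at most $C|t_{ij}|/C'$. So $\mathcal D_t$ has at least $cn$ singular values above $c\varrho^{-4k}\|t\|$. Since $\|\mathcal H\|\le C\varrho^2$, we obtain
$$|\hat{\mathsf p}(t)|\le\big(1+c\varrho^{-C}\|t\|^2/n\big)^{-cn},\qquad\mathsf p(0)\le C\varrho^C.\tag{5.3}$$

**The compact region.** Let $y=Z-z_0$ with $\|y\|\le\delta$, and choose $\Theta=\tau_0+(\gamma y+\bar\gamma y^*)/v$. For small $\delta$ we have $\mathcal H\ge c$, and (5.1) gives
$$\mathcal E(\det\mathcal H)^{-\beta/2}=\exp\big(-\tfrac\beta2\|Y\|_2^2+O(\|y\|\|Y\|^2)\big).$$
With (5.3), this proves the first bound in (c). For fixed $Y$ and $t$, (5.1) also gives $\hat{\mathsf p}(t)=e^{-v\operatorname{Tr}t^2/\beta}+o(1)$. Fourier inversion and dominated convergence prove (a).

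For (b), insert the weight $\|V^*BV-\langle H^{-1}B\rangle1_k\|_2^2$. This multiplies $\hat{\mathsf p}(t)$ by the Wick expectation of the weight for the covariance $n^{-1}(\mathcal H-2i\mathcal D_t/(\beta\sqrt n))^{-1}$. This covariance has norm at most $C/n$, so the factor is bounded. For fixed $t$ the covariance is $n^{-1}(1\otimes H^{-1}+o(1))$, so the factor tends to zero. Dominated convergence proves (b).

**The non-compact region.** Now $\|N\|\ge\delta/2$. Take the scalar $\Theta=\tau_1=\epsilon+(1-2\epsilon)\tau_0$, with $\epsilon>0$ small. For large $n$ it lies in $[\epsilon/2,1-\epsilon/2]$. Put
$$G(N)=\frac1n\log\frac{\det\mathcal H(D+N,\tau_1)}{\det\mathcal H(D,\tau_1)}.$$

Split $\mathbf g(\tau_1)^{1/2}\mathbf F(D+N)$ into its components parallel and orthogonal to the range of $\mathbf g(\tau_1)^{1/2}\mathbf F(D)$. The parallel component $P_\parallel$ is block triangular, with diagonal blocks $H(z_i,\tau_1)^{1/2}$. The orthogonal component $P_\perp$ has the blocks $N_{ij}g^{1/2}\dot F_\perp$, evaluated at $(z_i,\tau_1)$. Thus
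$$nG(N)=\log\det\big(1+|P_\perp P_\parallel^{-1}|^2\big).$$
For $\|N\|_2\le1$, the matrices $P_\perp$, $P_\parallel$ and $P_\parallel^{-1}$ are bounded. So (4.2) gives
$$c\epsilon\|N\|_2^2\le G(N)\le C\|N\|_2^2\qquad(\|N\|_2\le1),\tag{5.4}$$
with $c,C$ independent of $\epsilon$.

For larger $N$, put $N(s)_{ij}=e^{s(j-i)}N_{ij}$. This multiplies the rows and columns of $\mathbf g(\tau_1)^{1/2}\mathbf F(D+N)$ by exponentials of $s$. By the Cauchy–Binet formula, $s\mapsto G(N(s))$ is therefore convex.

Shift $s$ so that $\|N(0)\|_2=1$. Then $\|N(s)\|_2\le e^s$ for $s\le0$, and $\|N(s)\|_2\le e^{ks}$ for $s\ge0$. By (5.4), $G(N(s))$ increases by at least $c\epsilon/2$ over an interval $[-s_\epsilon,0]$. Its slope for $s\ge0$ is thus bounded below, and
$$G(N)\ge c\epsilon+c_\epsilon\log\|N\|_2\qquad(\|N\|_2\ge1).\tag{5.5}$$

Finally, $n^{-1}\log\det\mathcal H(D,\tau_1)\ge k\phi-C\epsilon^2-o(1)$, because $\tau_0$ is critical. Choose $\epsilon$ much smaller than $\delta^2$. The gain (5.4)–(5.5) then dominates this loss and the factor $\varrho^C$ in (5.3). This proves (c). ∎

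### 5.2 The conditional average of the Jacobian

Put $\tilde\zeta=J^{-1}\zeta^\sharp J$ and
$$\mathcal I(\zeta)=\int dJ\,e^{\frac\beta2\operatorname{Tr}\zeta\tilde\zeta}\int d\vartheta\,e^{-\frac\beta4\operatorname{Tr}(\vartheta+\zeta+\tilde\zeta)^2}.\tag{5.6}$$
The inner integral runs over $\mathcal S_J$ in the bulk, and over its positive cone at an edge. The function $\mathcal I$ is continuous, does not depend on $A$ or $T$, and satisfies $\mathcal I(0)>0$.

On $\{Q=0\}$, the matrices $a=TVW^{-1/2}$ and $b=(VZ^{\mathsf T}-AV)W^{-1/2}$ are isometries. With $\Lambda=\binom ba$ and $V_1=VW^{-1/2}$, define
$$\Gamma=\det\begin{pmatrix}V_1^*\dot F_\perp^*g\dot F_\perp V_1&V_1^*\dot F_\perp^*q\Lambda\\-\Lambda^*q\dot F_\perp V_1&\Lambda^*qFH^{-1}F^*q\Lambda\end{pmatrix}.\tag{5.7}$$

**Lemma 5.2.** *Uniformly in $(V,Z,S)$ with $Q=0$, we have $|\Gamma|\le C$ and*
$$\mathbb E'|\mathcal J|\le C|c_n''|\,\mathcal E,\qquad\mathbb E'\mathcal J=c_n''\,\mathcal E\,\big[\Gamma^{\beta k/2}v^{-d'/2}\mathcal I(\zeta)+o(1)\big].$$

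*Proof.* **Reduction to size $n-k$.** Complete $a$ and $b$ to unitary matrices $(a,a_\perp)$ and $(b,b_\perp)$ over $\mathbb F$, of determinant one. Under $\mathbb E'$ we have $U=ba^*+b_\perp U'a_\perp^*$, with $U'$ Haar of size $n-k$. Let $\Pi$ be the orthogonal projection onto $\mathcal V$, and put
$$\hat F(z)=F(z)(1-\Pi)+\dot F\Pi,\qquad L=b_\perp^*\oplus a_\perp^*,\qquad R(z)=-\Lambda^*q\hat F(z).$$
All three are bounded, whatever $V$ and $Z$ are. We have
$$\chi(z)=\det\big((z-X)(1-\Pi)+\Pi\big)=\det\begin{pmatrix}R(z)\\(1,-U')L\hat F(z)\end{pmatrix}.$$

Choose $(E_i',E_i)\in\mathrm{SU}(n)$, where $E_i$ has $n-k$ columns and $R(z_i)E_i=0$. Put $r_i=\det(R(z_i)E_i')$ and $F_i'=L\hat F(z_i)E_i$. Then $\chi(z_i)=r_i\det((1,-U')F_i')$.

By Lemma 4.2, $\mathbb E'\mathcal J$ is a constant times $\int dJ\,d\Theta\,\mathcal P$. Here $\mathcal P$ is the integrand of (4.4), multiplied by $\prod r_i$ for $\beta=1$ and by $\prod|r_i|^2$ for $\beta=2$. Congruence by the matrices $(E_i',E_i)$ shows that
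$$\mathcal P=\frac{\pm1}{\operatorname{Det}[J\otimes1_{n-k}]}\operatorname{Det}\begin{pmatrix}\hat{\mathbf F}^\sharp(J\otimes1)\mathbf g(\Theta)\hat{\mathbf F}&\mathbf R^\sharp\\-\mathbf R&0\end{pmatrix},\tag{5.8}$$
where $\hat{\mathbf F}=\bigoplus L\hat F(z_i)$ and $\mathbf R=\bigoplus R(z_i)$. The sign depends only on $n,k,\beta$. In these formulas the $z_i$ may be any points within $O(n^{-1/2})$ of $z_0$, with $V$ and $\Lambda$ held fixed.

**Upper bound.** Put $\theta=\Theta-\tau_0$ and $\mathcal G_\Theta=\mathbf g(\Theta)^{1/2}\mathbf F'$. The matrix in the numerator of (4.4) is
$$\mathcal G_\Theta^{\mathsf T}(J\otimes1)\mathcal G_\Theta\ \ (\beta=1),\qquad\mathcal G_{J\Theta J^{-1}}^*(J\otimes1)\mathcal G_\Theta\ \ (\beta=2).$$
By the Cauchy–Binet formula and the Cauchy–Schwarz inequality, it suffices to bound $\det|\mathcal G_\Theta|^2$.

Pad $|\mathcal G_\Theta|^2$ with the identity on the ranges of the $E_i'$. The result is a non-negative matrix $\mathcal H'$, which differs from $\mathcal H(D,\Theta)$ by a matrix of bounded rank and norm. Let $\mathcal H_0=\mathcal H(D,\tau_0)$ and $B=\mathcal H_0^{-1/2}\mathcal H'\mathcal H_0^{-1/2}$. Since $\partial_\tau\phi(z_i,\tau_0)=O(n^{-1/2})$ and $v\ge c_0$,
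$$\operatorname{Tr}(B-1)\le C(1+\sqrt n\|\theta\|),\qquad\|B-1\|_2^2\ge cn\|\theta\|^2-C.$$
Now use $\log x\le x-1-c(x-1)^2$ for $0\le x\le C$. This gives $\det|\mathcal G_\Theta|^2\le Ce^{-cn\|\theta\|^2}\det\mathcal H_0$, and hence
$$|\mathcal P|\le C\mathcal E\,e^{-cn\|\theta\|^2}.\tag{5.9}$$

Let $c_n''$ be $n^{-d'/2}$ times the constant of Lemma 4.2. Integrating (5.9) proves the bound on $\mathbb E'|\mathcal J|$ for $\beta=2$. For $\beta=1$, apply (5.9) to $k/2$ copies of the pair $z_i,\bar z_i$. This gives $\mathbb E'|\chi(z_i)|^k\le C|c_n''|e^{kn\operatorname{Re}h(z_i-z_0)}$, and Hölder's inequality yields the bound.

**Comparison with size $n$.** Let $\mathcal P^0$ be the integrand of (4.4) for $\mathbf F(D)$, with $n'=n$. Near the centre $D=z_0$, $\Theta=\tau_0$, we have
$$\mathcal P^0=\exp\Big(\frac{\beta n}2\Phi(D,J^{-1}D^\sharp J,\Theta)\Big).\tag{5.10}$$
The matrix defining $\mathcal P^0$ has a bounded inverse in a fixed complex neighbourhood of the centre. (For $\beta=2$ we treat $z_i$ and $\bar z_i$ as independent variables.) After padding with $J\otimes1_k$, it differs from the matrix in (5.8) by a matrix of bounded rank and norm.

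Hence $\mathcal P/\mathcal P^0$ is holomorphic and bounded in that neighbourhood. By Cauchy's estimate it is uniformly Lipschitz near the centre. At the centre it equals
$$\Big(\frac{|r|^2\det(F'^*gF')}{\det H}\Big)^{\beta k/2},$$
with $r$ and $F'$ taken at $z_0$.

**The value at the centre.** We claim that the quotient in parentheses is $\Gamma$. Its numerator is the determinant of $\hat F^*L^*gL\hat F$, bordered by $R^*$ and $-R$ as in (5.8). Direct multiplication gives
$$L^*gL=g-g\Lambda\Lambda^*g-\tau_0(1-\tau_0)\,q\Lambda\Lambda^*q,\qquad\Lambda^*g\Lambda=1,\qquad\Lambda^*q\Lambda=0.$$
The term $q\Lambda\Lambda^*q$ is removed by row operations with the border. The term $g\Lambda\Lambda^*g$ arises from a Schur complement with respect to $\Lambda^*g\Lambda$. So the numerator equals
$$\det\begin{pmatrix}K^*gK&K^*q\Lambda\\-\Lambda^*qK&0\end{pmatrix},\qquad K=(\Lambda,\hat F).$$

Now $\Lambda=FV_1+\dot FV_1Z_1$ for some $k\times k$ matrix $Z_1$. Therefore
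$$K=(F,\dot FV_1)\begin{pmatrix}V_1&1-\Pi\\Z_1&(V_1^*V_1)^{-1}V_1^*\end{pmatrix},$$
and the last factor has a determinant of modulus one. We may thus replace $K$ by $(F,\dot FV_1)$. The Schur complement with respect to $F^*gF=H$ is the matrix in (5.7). This proves the claim, and also $|\Gamma|\le C$.

**Laplace's method.** Put $\theta=\vartheta/\sqrt{nv}$ and $\alpha=\omega\gamma/\sqrt{v\kappa}$. For bounded $\vartheta$, (5.1) and (5.10) give
$$\mathcal P/\mathcal E=\Gamma^{\beta k/2}\exp\Big(\tfrac\beta2\operatorname{Tr}\zeta\tilde\zeta-\tfrac\beta4\operatorname{Tr}(\vartheta-\alpha\zeta-\bar\alpha\tilde\zeta)^2\Big)+o(1),$$
and (5.9) provides domination.

In the bulk, the domain of $\vartheta$ exhausts $\mathcal S_J$. The shift $\alpha\zeta+\bar\alpha\tilde\zeta$ lies in the complex span of $\mathcal S_J$; for $\beta=1$ this holds because $\alpha$ is real and $J\zeta+\zeta J$ is antisymmetric. So the Gaussian integral does not depend on $\alpha$.

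At the outer edge, $\sigma\to0$ gives $\alpha\to-1$, and the domain tends to $\{\vartheta\ge0\}$. At the inner edge, $\alpha\to1$ and the domain tends to $\{\vartheta\le0\}$, and we substitute $-\vartheta$ for $\vartheta$. In each case we obtain (5.6). ∎

**Proposition 5.3.** *For bounded measurable symmetric $f$ with compact support,*
$$\mathbb E\sum_{\mathcal V}f(\zeta)\operatorname{sgn}\mathcal J=C_n\Big[\int_{\mathbb F^{k\times k}}(f\mathcal I)(\operatorname{spec}Y)\,e^{-\beta\|Y\|_2^2/2}dY+o(1)\Big],\tag{5.11}$$
$$\mathbb E\sum_{\mathcal V}|f(\zeta)|\le C|C_n|\Big[\int_{\mathbb F^{k\times k}}|f(\operatorname{spec}Y)|\,e^{-c\|Y\|^2}dY+o(1)\Big].\tag{5.12}$$

*Proof.* Fix $Y$. By Lemma 5.1(b), $W\to1$ and $\Lambda-FV\to0$ in probability. By (4.1), the four blocks in (5.7) are asymptotically $\sigma$, $\bar\gamma$, $-\gamma$ and $v$ times the identity. Thus
$$\Gamma=(\sigma v+|\gamma|^2)^k+o(1)=(v\kappa)^k+o(1)$$
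in probability. Insert both lemmas into (4.3), with $dZ=(n\kappa)^{-\beta k^2/2}dY$, and use Lemma 5.1(c) for domination. The factors that depend on the ensemble multiply to
$$\kappa^{-\beta k^2/2}\,v^{-d/2}\,v^{-d'/2}\,(v\kappa)^{\beta k^2/2}=1.\qquad∎$$

### 5.3 Removing the signs

Let $\beta=1$, and let $x_1<\dots<x_{2j}$ be the real elements of the selected set. Then $\operatorname{sgn}\mathcal J=(-1)^N$, where $N$ counts the real eigenvalues in $(x_1,x_2)\cup\dots\cup(x_{2j-1},x_{2j})$.

This defines the signed sums in (5.11) for every simple conjugation-symmetric configuration. For continuous $f$, they are continuous on the set of such configurations.

**Lemma 5.4.** *Let $\xi$ be a simple conjugation-symmetric point process with finite local moments. Suppose that its expected signed sums equal those of $\xi^0\in\{\mathrm{Gin}_1^{\rm bulk},\mathrm{Gin}_1^{\rm edge}\}$, for all even $k$ and all continuous compactly supported $f$. Then $\xi$ and $\xi^0$ have the same law.*

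*Proof.* The equality extends to bounded measurable $f$ with compact support. Define spins $\mathsf s(x)=\pm1$ by $\mathsf s(0)=1$ and $\mathsf s(x)\mathsf s(y)=(-1)^{\xi((x,y])}$ for real $x<y$. Let $G$ be $1$, or the sum of a bounded compactly supported function over tuples of distinct points in the open upper half-plane.

For $x_1\le\dots\le x_{2j}$, let $\Psi(x)$ be the difference between the values of $\mathbb E[G\prod_i\mathsf s(x_i)]$ for $\xi$ and for $\xi^0$. We show by induction on $j$ that $\Psi=0$. The case $j=0$ is part of the hypothesis. For $j\ge1$, the induction hypothesis makes $\Psi$ vanish when two arguments coincide. Extend $\Psi$ antisymmetrically to $\mathbb R^{2j}$.

For disjoint intervals $(a_i,b_i]$, the product $\prod_i(\mathsf s(b_i)-\mathsf s(a_i))$ is $(-4)^j$ times the signed count of the ways to choose one point in each interval. So the mixed difference of $\Psi$ vanishes on every box with disjoint sides. By antisymmetry it also vanishes on boxes with two identical sides. By subdivision it vanishes on all boxes. The box with opposite corners $x$ and $(y,\dots,y)$ gives
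$$\Psi(x)=\sum_{i=1}^{2j}\Psi(x_1,\dots,x_{i-1},y,x_{i+1},\dots,x_{2j}).\tag{5.13}$$

For $j=1$ and $G=1$, this says that the two-spin functions of the two processes differ by $\psi(x_1)-\psi(x_2)$, for a bounded function $\psi$.

Fix an integer $M$. By (G2), there are arbitrarily large sets of points, arbitrarily far to the left, whose spins have pairwise correlations at most $1/M$ under $\xi^0$. By the pigeonhole principle, we can select $y_1,\dots,y_M$ among them on which $\psi$ varies by at most $1/M$. Then $M^{-1}\sum_m\mathsf s(y_m)$ has second moment at most $3/M$ under both processes.

Return to general $j$ and $G$. Take these points to the left of $x_1$, and average (5.13) over $y=y_1,\dots,y_M$. The Cauchy–Schwarz inequality gives $|\Psi(x)|\le CM^{-1/2}$, so $\Psi=0$.

The number of real points in an interval is the increasing limit of $\frac12\sum_i(1-\mathsf s(x_i)\mathsf s(x_{i+1}))$ along dyadic partitions. Hence all joint moments of real and non-real counts agree. By (G1), these moments determine the law. ∎

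### 5.4 Proof of Theorem 2.3

We first determine the limit of (5.11). By polar decomposition, a Ginibre matrix has the form (1.2), with $A=0$ and $T$ independent of $U$. By Appendix A, there are events for $T$ of probability $1-o(1)$ on which Assumptions 2.1 hold uniformly, at $z_0=1/2$ (bulk) and at $z_0=1$ (edge), with $\kappa\to1$ and $\omega=1$.

Formula (5.11) holds along every admissible sequence, so it holds uniformly on these events and can be averaged over $T$. By the moment bounds in (G1), the complementary events contribute $o(1)$. For continuous $f$, the right side of (5.11) therefore converges to the expected signed sum of the Ginibre limit.

Choose $f\ge0$ supported near $0$, so that the integral in (5.11) is non-zero. It follows that $C_n$ converges. Neither $C_n$ nor the integral depends on $A$ or $T$. Hence, for every ensemble satisfying Assumptions 2.1, the expected signed sums converge to those of the Ginibre limit.

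For $\beta=2$ there are no signs. So all factorial moments converge, and the theorem follows from (G1).

Let $\beta=1$. Any conjugation-symmetric set of $N$ points has at least $\binom{\lfloor N/2\rfloor}{k/2}$ symmetric subsets of size $k$. So (5.12) bounds all local moments of $\xi_n$, and $\xi_n$ is tight.

Two close eigenvalues lie in a symmetric set of size $2$ or $4$, or else force a close conjugate pair. Matrices $Y$ with a multiple eigenvalue form a null set. Hence (5.12), with $k=2$ and $k=4$, shows that every subsequential limit is simple. The signed sums pass to this limit by continuity and uniform integrability, and Lemma 5.4 identifies it. ∎

## 6 Proof: Non-real points for real ensembles

We prove Theorem 3.1. Take $k=2l$ and select the eigenvalues $z_1,\dots,z_l,\bar z_1,\dots,\bar z_l$, where $\zeta_i=\sqrt{n\kappa}(z_i-z_0)$ is bounded. Then $\mathcal J\ge0$. Put
$$\eta=z_0-\bar z_0,\qquad Z_0=\operatorname{diag}(z_01_l,\bar z_01_l),\qquad\mathcal E=\exp\Big(2n\operatorname{Re}\sum_{i\le l}h(z_i-z_0)\Big).$$
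Note that $F(\bar z_0)=\bar F=F-\eta\dot F$. The coupling between $z_0$ and $\bar z_0$ is described by
$$\sigma'=\langle\bar H^{-1}\dot F_\perp^*g\dot F_\perp\rangle,\quad\gamma'=\langle\bar H^{-1}F^{\mathsf T}q\dot F_\perp\rangle,\quad v'=\langle\bar H^{-1}F^{\mathsf T}qFH^{-1}F^*q\bar F\rangle,$$
and by $\mathcal K=\sigma'v'+|\gamma'|^2$. We have $\sigma'\ge c$ by (4.2), and $v'\ge c$ by (3.1).

### 6.1 The integral over frames

Choose a unitary basis of $\mathbb C^{2l}$ in which real frames have the form $(V,\bar V)$. Real matrices near the $\mathrm O(2l)$-orbit of $Z_0$ are then orthogonally conjugate to
$$Z=Z_0+\begin{pmatrix}y&u\\\bar u&\bar y\end{pmatrix},\qquad u=u^{\mathsf T}.$$
Indeed, antisymmetric $u$ give the tangent space of the orbit. The orbit has volume $c|\eta|^{l(l-1)}$, and the integrand in (4.3) is invariant under orthogonal conjugation. So $dZ$ can be replaced by $c|\eta|^{l(l-1)}(1+O(\|y\|+\|u\|))\,dy\,du$.

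**Domination.** Every block $F(z)^*qF(z')$ formed from selected eigenvalues is close to $\Delta$, to $F^{\mathsf T}qF$, or to the complex conjugate of one of them. Since $v,v'\ge c$, (5.3) remains valid. The bounds (5.4)–(5.5) hold with $\tau_1=\tau_0$ and $\epsilon=c_0$, and now there is no loss.

If the Schur form of $Z$ is $D+N$, its symmetric part is within $C(\|N\|+n^{-1/2})$ of $\operatorname{Re}z_0$. The singular values of its antisymmetric part are equally close to $\operatorname{Im}z_0$. So $Z$ is within $C(\|N\|+n^{-1/2})$ of the orbit. This gives Gaussian domination in $\sqrt n\,(y,u)$ near the orbit, and an exponentially small contribution elsewhere.

**Expansion.** Let $y,u=O(n^{-1/2})$. A unitary matrix $1+O(n^{-1/2})$ conjugates $Z$ to block upper triangular form. Its diagonal blocks are $z_0+y+O(1/n)$ and $\bar z_0+\bar y+O(1/n)$, and its upper block is $N=2u+O(1/n)$.

We expand $\Phi$ at $(Z_0,Z_0^*,\tau_0)$. It is invariant under conjugation by $\operatorname{diag}(e^{it},e^{-it})$, so diagonal and off-diagonal blocks decouple at second order. The diagonal blocks give two copies of (5.1). By a Schur complement with respect to $H$, the off-diagonal blocks give
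$$\sigma'\|N\|_2^2+\gamma'\operatorname{Tr}\theta_{21}N+\bar\gamma'\operatorname{Tr}N^*\theta_{12}-v'\operatorname{Tr}\theta_{12}\theta_{21}.$$

A real symmetric $\theta$ is specified by a Hermitian block $\theta_{11}$ and a symmetric block $\theta_{12}$. In (5.2) we choose $\theta_{11}=(\gamma y+\bar\gamma y^*)/v$ and $\theta_{12}=2\gamma'u/v'$. With $y=Y/\sqrt{n\kappa}$, the Fourier inversion of Lemma 5.1 gives
$$c_n'\mathcal E|\mu_Z|=v^{-l^2/2}\,v'^{-l(l+1)/2}\exp\big(-\|Y\|_2^2-2n\mathcal K\|u\|_2^2/v'\big)+o(1).$$
After integration over $u$, and including the Jacobian, the factor that depends on the ensemble is
$$|\eta|^{l(l-1)}\,\kappa^{-l^2}\,v^{-l^2/2}\,\mathcal K^{-l(l+1)/2}.\tag{6.1}$$

The proof of Lemma 5.1(b) shows that, in probability, $V^*BV$, $\bar V^*B\bar V$ and $V^*B\bar V$ are asymptotically $\langle H^{-1}B\rangle1_l$, $\langle\bar H^{-1}B\rangle1_l$ and $0$. Also $\Lambda=(FV,\bar F\bar V)+o(1)$. The identification of $\Gamma$ in Lemma 5.2 did not use that $z_0$ is real or that $Z$ is close to $z_0$. By (5.7),
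$$\Gamma=(v\kappa\mathcal K)^l+o(1)\quad\text{in probability}.\tag{6.2}$$

### 6.2 The conditional average of the Jacobian

We use (5.8) with $D=\operatorname{diag}(z_1,\dots,z_l,\bar z_1,\dots,\bar z_l)$. Let $x$ be the upper left $l\times l$ block of $J$.

**Domination.** We claim that
$$|\mathcal P|\le C\mathcal E\,e^{-cn(\|\theta\|^2+\|x\|^2)}.\tag{6.3}$$
The bound on $\det|\mathcal G_\Theta|^2$ that led to (5.9) still holds, since $v,v'\ge c$. So we may assume that $\|\theta\|$ is small and that $\mathcal G_\Theta$ is injective.

Embed the range of $\mathcal G_\Theta$ into $\mathbb C^{2nk}$ by the real isometry $L^*$, and let $P$ be the projection onto it. Applying $\log t\le t-1$ to the squared singular values of a contraction gives
$$|\det\mathcal G_\Theta^{\mathsf T}(J\otimes1)\mathcal G_\Theta|\le\det|\mathcal G_\Theta|^2\,\exp\big(-\tfrac12\|(1-\bar P)(J\otimes1)P\|_2^2\big).$$

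Let $P_0$ be the projection onto the range of $\mathbf g(\tau_0)^{1/2}\mathbf F(Z_0)$. Up to a matrix of bounded rank and norm, $P-P_0$ has norm $O(\|\theta\|+n^{-1/2})$. Hence $\|P-P_0\|_2\le C(1+\sqrt n\|\theta\|)$. From $\bar F=F-\eta\dot F$ we get
$$\|(1-\bar P_0)(J\otimes1)P_0\|_2^2=2n|\eta|^2\sigma'\|x\|_2^2.$$
The squared norm in the exponent is therefore at least $cn\|x\|^2-C(1+n\|\theta\|^2)$. Being non-negative, it is also at least any small positive multiple of this quantity. This proves (6.3).

**Expansion.** Near $x=0$, write $J=w^{\mathsf T}J_xw$, with $w=\operatorname{diag}(1,j)$, $j\in\mathrm U(l)$ and
$$J_x=\begin{pmatrix}x&-(1-xx^*)^{1/2}\\(1-x^*x)^{1/2}&x^*\end{pmatrix}.$$
As coordinates on $\mathcal S_J$ take the Hermitian block $\theta_{11}$ and the antisymmetric block $x'=(J\theta)_{11}$. Then
$$dJ\,d\Theta=c\,(1+O(\|x\|))\,dj\,dx\,d\theta_{11}\,dx'.$$
As before, $\mathcal P/\mathcal P^0$ is bounded and holomorphic, now also in the entries of $J$ and $J\theta$. It is thus uniformly Lipschitz. At $D=Z_0$, $\theta=0$, $x=0$ it equals $\Gamma^l$.

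Congruence by $\operatorname{diag}(e^{it},e^{-it})$ rotates $(x,x')$ and fixes the other coordinates. So $(x,x')$ decouple from them in the second-order expansion of $n^{-1}\log\mathcal P^0$. At $x=x'=0$ the Pfaffian reduces to a determinant, and $\mathcal P^0$ is the unitary integrand (5.10) with $l$ in place of $k$.

To find the quadratic form in $(x,x')$, we may take $D=Z_0$, $\theta_{11}=0$ and $j=1$. To first order, the diagonal blocks of the matrix defining $\mathcal P^0$ are
$$B_1=x\otimes F^{\mathsf T}gF+x'\otimes F^{\mathsf T}qF,\qquad B_2=x^*\otimes F^*g\bar F-x'^*\otimes F^*q\bar F.$$
The lower left block is $(1-x^*x)^{1/2}\otimes H$, plus a second-order multiple of $\Delta$. The latter does not contribute, since $\langle H^{-1}\Delta\rangle=0$. So the quadratic part of $\frac2n\log\mathcal P^0$ is
$$\tfrac1n\operatorname{Tr}\big[(1\otimes\bar H^{-1})B_1(1\otimes H^{-1})B_2\big]-\|x\|_2^2.$$
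Using $FH^{-1}F^*g\bar F=\bar F+\eta\dot F_\perp$, this equals
$$-|\eta|^2\sigma'\|x\|_2^2-v'\|x'\|_2^2+2i\operatorname{Im}\big(\eta\gamma'\operatorname{Tr}x'x^*\big).$$
Each of the $l(l-1)/2$ pairs $(x_{ab},x'_{ab})$ contributes a Gaussian integral proportional to $(|\eta|^2\mathcal K)^{-1}$. With the domination (6.3), we obtain, uniformly,
$$\mathbb E'\mathcal J=c_n''\,\mathcal E\,\big[\Gamma^l\,(|\eta|^2\mathcal K)^{-l(l-1)/2}\,v^{-l^2/2}\,\mathcal I(\zeta)+o(1)\big].\tag{6.4}$$
Here $\mathcal I$ is the bulk function (5.6) for $\beta=2$ and size $l$.

### 6.3 Proof of Theorem 3.1

By (6.1), (6.2) and (6.4), the factors that depend on the ensemble multiply to
$$|\eta|^{l(l-1)}\kappa^{-l^2}v^{-l^2/2}\mathcal K^{-l(l+1)/2}\cdot(v\kappa\mathcal K)^{l^2}\cdot(|\eta|^2\mathcal K)^{-l(l-1)/2}v^{-l^2/2}=1.$$
For continuous $f$, we thus obtain (5.11) in its unitary form, with $k=l$ and with a constant that depends only on $n$ and $l$. The real Ginibre matrix satisfies the hypotheses at $z_0=i/2$ with probability $1-o(1)$ (Appendix A). Comparing with it as in Section 5.4 shows that all factorial moments of $\xi_n$ converge to those of $\mathrm{Gin}_2^{\rm bulk}$. ∎

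## 7 Discussion

A passage from singular values to eigenvalues, resembling the one used in [4, 5] for bi-invariant matrices, holds under an arbitrary bounded additive deformation once the singular values are allowed to depend on the spectral parameter. The single function $\phi(z,\tau)$ locates the bulk and the edges and fixes the local scale. Everything else cancels between the integral over frames and the average of the Jacobian.

Some cases are not covered.

- For the orthogonal group, we have not treated non-real edge points. There $\sigma'\to0$, and (6.3) is lost.
- Assumptions 2.1 exclude edge points with $\gamma=0$, outer edge points where $z_0-A$ has small singular values, and inner edges when $T$ has small singular values.
- We obtain no rate of convergence.
- Corollary 3.3 concerns bulk intervals for the ensembles (1.2). It does not cover every ensemble for which [15] predicts the square root law.

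## Appendix A Verification of the assumptions

**Ginibre matrices.** Here $A=0$, and $\|T\|\le3$ with probability $1-o(1)$. The spectrum of $T^2$ converges to the Marchenko–Pastur law, whose transform $m(t)=\lim\langle(t+T^2)^{-1}\rangle$ satisfies $tm^2+tm=1$.

Let $r=|z|^2\in(0,1)$. The critical point equation is $r\langle H^{-1}\rangle=1$, and in the limit its solution is $\tau=1-r$. Moreover $\partial_r\max_\tau\phi=(1-\tau)/r\to1$. So the bulk assumptions hold at $z_0=1/2$ and at $z_0=i/2$, with $\kappa\to1$. Condition (3.1) holds at $i/2$, because $T^2+1/4\ge1/4$.

At $z=1$, $\tau=0$, we have $H=1$ and $\partial_\tau\phi=\langle T^2\rangle-1=O(1/n)$ in probability. Also $v\to1$, and $\gamma$ is real and tends to $-1$. So the outer edge assumptions hold, with $\kappa\to1$ and $\omega=1$.

**Proof of Corollary 2.5.** Condition on $U_2$, and take $T=\Sigma U_2$ and $S=|T|^2$. By the third inequality in (2.4), there are $\epsilon,\delta>0$ with the following property. For large $n$, the spectral projections $P$ of $|z-A|^2$ and $P'$ of $S$ on $[0,\epsilon]$ have ranks summing to at most $(1-\delta)n$.

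The range of $P'$ is distributed as the range of a standard Gaussian matrix $G$ with $\operatorname{rank}P'$ columns. With probability $1-o(1)$, $\|G\|\le3\sqrt n$, and the rectangular Gaussian matrix $(1-P)G$ has least singular value at least $c\sqrt n$. On this event $\|PP'\|\le1-c$. Therefore
$$|z-A|^2+S\ge\epsilon(2-P-P')\ge c.$$
By asymptotic freeness [23], $\phi$ and its derivatives then converge in probability to those of $\phi_\infty$, locally uniformly in $\tau\in(0,1)$.

Let $h_\tau=(1-\tau)m_z+\tau s$. Since $h_\tau\le m_z+\tau\|s\|$, freeness gives
$$(1-\tau)\,\partial_\tau\phi_\infty=\varphi(h_\tau^{-1}s)-1\ge\varphi\big((m_z+\tau\|s\|)^{-1}\big)\varphi(s)-1.$$
By the first inequality in (2.4), this is positive for small $\tau$. In the same way, the second inequality makes $\partial_\tau\phi_\infty$ negative near $\tau=1$. In particular $s\ne m_z$, so $\partial_\tau^2\phi_\infty<0$, and there is a unique critical point in $(0,1)$.

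Thus the bulk assumptions hold with probability $1-o(1)$, and $\kappa\to\kappa_\infty(z)>0$. If $\beta=1$ and $z\notin\mathbb R$, the trace in (3.1) tends to $\varphi(|s-(z-a^*)(z-a)|^2)>0$. Theorems 2.3 and 3.1, applied conditionally on $U_2$, finish the proof. ∎
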